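\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newenvironment{rem}{\medskip\noindent\textsl{Remark.}}{\medskip}
\numberwithin{equation}{section}

\newcommand{\Integer}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ad}{\operatorname{ad}}

\title{Subfactors of prime index and of index 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a version of Burnside's theorem on groups of prime degree for subfactor planar algebras.
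A planar subalgebra of a subgroup subfactor planar algebra of prime index is either 2-supertransitive, or is the planar algebra of an affine group.
It follows that a vertex-transitive graph of prime order has no quantum symmetry, unless it is complete or empty.
At the composite index 6, we prove that no algorithm can decide whether a given weed extends to the principal graphs of a subfactor, or to those of a finite depth subfactor.
\end{abstract}

\section{Introduction}

Izumi, Morrison, Penneys, Peters and Snyder \cite{IMPPS} showed that the irreducible subfactor standard invariants at index 5 are Temperley-Lieb and those of subgroup subfactors.
They contrast this with index 6, where composite subfactors appear.
This article proves one theorem on each side of that contrast.

At index 5 there are two standard invariants which are not 2-supertransitive, and they come from $1\subset\Integer/5\Integer$ and $\Integer/2\Integer\subset D_{10}$.
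Both are of the form $E\subset \F_p\rtimes E$, with $E$ a proper subgroup of $\F_p^\times$.
Burnside proved that a transitive group of prime degree is either doubly transitive or one of these affine groups.
A subgroup subfactor planar algebra can have planar subalgebras which do not come from any group, Temperley-Lieb being an example.
We show that Burnside's dichotomy holds for all of them.

\begin{thm}\label{thm:prime}
Let $p$ be a prime, and let $\cP$ be a planar subalgebra of the planar algebra of a subgroup subfactor $R^G\subset R^{G_0}$ of index $p$.
Then either $\cP$ is 2-supertransitive, or $\cP$ is the planar algebra of the subgroup subfactor for $E\subset\F_p\rtimes E$, for a proper subgroup $E$ of $\F_p^\times$.
In the second case $\cP$ is generated by its 2-boxes.
\end{thm}

No assumption is made on the depth of $\cP$.
In the language of quantum permutation groups, the theorem reads as follows.

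\begin{cor}\label{cor:graphs}
A quantum permutation group of prime degree $p$ which contains a $p$-cycle and is not doubly transitive is a classical subgroup of $\F_p\rtimes\F_p^\times$.
In particular, a vertex-transitive graph or digraph of prime order which is neither complete nor empty has no quantum symmetry.
\end{cor}

The question for graphs was studied by Banica, Bichon and Chenevier \cite{BBC}.
They proved the absence of quantum symmetry when $p>6^{\varphi(k)}$, where $k$ is the order of the group of multipliers preserving the graph.
This leaves out large $k$, and in particular the Paley graphs, for which $k=(p-1)/2$.
Chassaniol \cite{Chassaniol} treated the Paley graphs on 13 and 17 vertices.
For the pentagon, generation by a 2-box goes back to Bisch and Jones \cite{BJ}, whose result is used in \cite{IMPPS}.

Our proof bounds the dimension of the 3-box space from below by reducing modulo $p$.
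Treating functions on $\F_p$ as polynomials is an idea from the classical proofs of Burnside's theorem by Wielandt and by Dress, Klin and Muzychuk \cite{Wielandt,DKM}.
The new point is that certain planar operations on 3-boxes then become operations in the Weyl algebra, and these suffice to generate everything.

Our second theorem concerns the method of classification.
The results up to index $5\frac14$ \cite{MS,JMS,IMPPS,AMP} are obtained by listing weeds, which are initial segments of possible principal graph pairs, and deciding for each one whether it extends to the principal graphs of a subfactor.
At index 5 this question is now decidable, since the list of principal graphs is known.

\begin{thm}\label{thm:six}
There is no algorithm which decides, given a weed, whether it is a truncation of the principal graphs of a subfactor of index 6.
The same holds for finite depth subfactors of index 6.
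\end{thm}

Index 6 has long been known to be wild in other senses.
Every quotient of $\Integer/2\Integer*\Integer/3\Integer$ in which the two factors survive gives a subfactor \cite{BH}, and a single standard invariant can arise from unclassifiably many hyperfinite subfactors \cite{BNP,BV}.
Theorem \ref{thm:six} shows that the basic step of the classification is itself unsolvable there, even for finite depth.
The undecidability comes from group theory: we use the theorems of Novikov and Boone, and of Slobodskoi \cite{Slob}, in the spirit of \cite{BW}.
The work lies in recovering relations in a group from an unlabelled graph pair.

These results fall short of a classification at either kind of index.
Theorem \ref{thm:prime} does not apply to an arbitrary subfactor of prime index, and it does not analyse the 2-supertransitive case further.
The weeds in Theorem \ref{thm:six} force an intermediate subfactor, so it says nothing about the question raised in \cite{IMPPS} on non-composite subfactors of index 6.

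Theorem \ref{thm:prime} and Corollary \ref{cor:graphs} are proved in Section \ref{sec:prime}, and Theorem \ref{thm:six} in Section \ref{sec:six}.
The two sections are independent.

\section{Prime index}\label{sec:prime}

\subsection{Spin models}

The spin planar algebra $\cS$ on a finite set $\Omega$ has as $n$-boxes the complex functions on $\Omega^n$ \cite{Jones}.
Up to normalisation, its operations are the evaluations of planar networks.
Such a network is drawn in a disc, with vertices $x_1,\dots,x_n$ in cyclic order on the boundary, some internal vertices, and some polygons labelled by functions of their vertices.
One multiplies the labels and sums over the values of the internal vertices.

If $G$ acts transitively on $\Omega$ with point stabiliser $G_0$, the invariant functions $\cS^G$ form the planar algebra of $R^G\subset R^{G_0}$ \cite{Jones,Gupta}.
The \underline{crossing} is the 4-box $\delta_{x_1x_3}\delta_{x_2x_4}$.
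A planar subalgebra containing the crossing is closed under evaluation of all networks, planar or not.
In particular it is closed under permuting variables and under pointwise products.

A transitive group of prime degree $p$ contains a $p$-cycle.
So in Theorem \ref{thm:prime} we may take $\Omega=\F_p$ and assume that $\cP$ consists of translation invariant functions.
We do so for the rest of this section.
The first lemma is due to Schur, and we include its short proof.

\begin{lem}\label{lem:schur}
There is a subgroup $E$ of $\F_p^\times$ such that $\cP_2$ consists of the functions $c(x-y)$ with $c$ invariant under $E$.
\end{lem}
\begin{proof}
Regard $\cP_2$ as a space of functions on $\F_p$.
It contains $1$ and $\delta_0$, and it is closed under pointwise product and convolution.
Hence it is spanned by the indicator functions of the blocks of a partition, and $\{0\}$ is a block.

Let $B$ be a block and $r\ne p$ a prime.
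The $r$-th convolution power of $1_B$ is constant on blocks, and is congruent to $1_{rB}$ modulo $r$.
So $rB$ is a union of blocks.
Since such primes generate $\F_p^\times$, this group permutes the blocks.
The block containing $1$ is therefore a subgroup $E$, and the other nonzero blocks are its cosets.
\end{proof}

If $E=\F_p^\times$, then $\dim\cP_2=2$ and $\cP$ is 2-supertransitive.
From now on we assume that $E$ is proper, so that its order $k$ satisfies
\[
2k\le p-1 .
\]
Write $A=\F_p\rtimes E$, and let $\cQ$ be the planar subalgebra generated by $\cP_2$.
Then $\cQ\subset\cP$ and $\cQ\subset\cS^A$.

\subsection{The 3-box space}

Let $V$ be the space of functions $\F_p\to\F_p$, identified with the polynomials of degree less than $p$.
It has the basis $1,x,\dots,x^{p-1}$, and we write $e_{ij}$ for the corresponding matrix units.
Let $D$ be differentiation.
Define $T$ by $Tx^i=x^{i+1}$ for $i<p-1$ and $Tx^{p-1}=0$.
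Then $DT-TD=1$; on $x^{p-1}$ this holds because $p=0$ in $\F_p$.

\begin{lem}\label{lem:weyl}
Let $\cB$ be a unital subalgebra of $\End(V)$ which contains $T^k$ and $D^k$ and is stable under $\ad(T)^k$.
Then $\cB$ contains $e_{ij}$ whenever $i\equiv j \pmod k$.
\end{lem}
\begin{proof}
The operator $T^jD^j$ multiplies $x^i$ by $i(i-1)\cdots(i-j+1)$.
So these operators, for $0\le j<p$, form a basis of the diagonal matrices.
Say that $f=\sum_{j\le m}c_jT^jD^j$ has order $m$ if $c_m\neq0$.
The element $T^kD^k$ of $\cB$ has order $k$.

Suppose that $f\in\cB$ has order $m$, with $2\le m\le k$.
By the Leibniz rule,
\[
[D^k,f]=\sum_{j\le m-1}c_j'\,T^jD^{j+k},\qquad c'_{m-1}=mk\,c_m\ne0 .
\]
Since $[T,T^jD^l]=-l\,T^jD^{l-1}$, we obtain
\[
\ad(T)^k\big([D^k,f]\big)=(-1)^k\sum_{j\le m-1}\frac{(j+k)!}{j!}\,c_j'\,T^jD^j\ \in\ \cB .
\]
This has order $m-1$, because $m-1+k<p$.

By induction $\cB$ contains an element $c_0+c_1TD$ of order 1.
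Its eigenvalues $c_0+c_1i$ are distinct, so $\cB$ contains every $e_{ii}$.
Finally $T^ke_{ii}=e_{i+k,i}$ for $i+k<p$, and $D^ke_{ii}$ is a nonzero multiple of $e_{i-k,i}$ for $i\ge k$.
\end{proof}

\begin{prop}\label{prop:three}
Every $A$-invariant function on $\Omega^3$ lies in $\cQ_3$.
\end{prop}
\begin{proof}
Take the integer valued functions in $\cQ_3$ and reduce them modulo $p$.
To such a function $f$ associate the operator on $V$ with kernel $f(x,y,0)$.
By translation invariance this kernel determines $f$ modulo $p$.
We obtain a subspace $\cA\subset\End(V)$.
Integer vectors which are independent modulo $p$ are independent over $\mathbb C$, so $\dim\cQ_3\ge\dim\cA$.

Let $U$ be multiplication by $x$ on $V$.
We claim that $\cA$ is a unital algebra, contains $U^k$ and $D^k$, and is stable under $\ad(U)^k$.
\begin{itemize}
\item Composition of operators is the planar operation $\sum_w f(x,w,z)g(w,y,z)$, and the identity is $\delta_{xy}$.
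\item The function $t\mapsto t^k$ on $\F_p$ is $E$-invariant, so it is the reduction of an integer valued $E$-invariant function $c$.
The 3-box $\delta_{xy}\,c(x-z)$ gives $U^k$.
\item The operator $D^k$ commutes with translations and with scaling by $E$.
So its kernel is an $E$-invariant function of $x-y$, which again lifts to $\cP_2$.
\item The map $\ad(U)^k$ multiplies a kernel by $(x-y)^k$.
This is induced by the planar operation $f\mapsto c(x-y)f(x,y,z)$.
\end{itemize}

Say that $M\in\End(V)$ has degree at most $j$ if its entries in the monomial basis vanish at the positions $(i',i)$ with $i'>i+j$.
Its $j$-symbol is then the part of $M$ supported on $i'=i+j$.
Symbols are multiplicative.
Let $\cB$ be the span of the symbols of elements of $\cA$, over all $j$, so that $\dim\cB=\dim\cA$.
We have $Ux^{p-1}=x$, so $U$ has degree at most 1 and symbol $T$.
The operator $D$ has degree at most $-1$ and is its own symbol.
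Thus $\cB$ satisfies the hypotheses of Lemma \ref{lem:weyl}, and
\[
\dim\cQ_3\ \ge\ \#\{(i,j):0\le i,j<p,\ i\equiv j \!\!\pmod k\}.
\]
Each $x^i$ is an eigenvector for $E$, and two of them have the same character exactly when their exponents agree modulo $k$.
So the right hand side is the dimension of the commutant of $E$ on the permutation module $V$.
This is the number of orbits of $E$ on $\Omega^2$, which is the number of orbits of $A$ on $\Omega^3$.
\end{proof}

\subsection{Recovering the group}

We use twice the fact that an element of $A$ is determined by its values at two distinct points.

\begin{lem}\label{lem:crossing}
The crossing lies in $\cQ$.
\end{lem}
\begin{proof}
The crossing is the sum of the indicator functions of the $A$-orbits of tuples $(c_1,c_2,c_3,c_4)$ with $c_1=c_3$ and $c_2=c_4$.
Fix such a tuple, and choose $c\notin\{c_1,c_2\}$, which is possible as $p\geq3$.
Take indices modulo 4, and let $t_j$ be the indicator function of the orbit of $(c,c_j,c_{j+1})$.
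By Proposition \ref{prop:three}, the planar network
\[
F(x_1,x_2,x_3,x_4)=\sum_y\ \prod_{j=1}^4 t_j(y,x_j,x_{j+1})
\]
defines an element of $\cQ_4$.

If a summand is nonzero, there are $\alpha_j\in A$ carrying $(c,c_j,c_{j+1})$ to $(y,x_j,x_{j+1})$.
Then $\alpha_j$ and $\alpha_{j+1}$ agree at the distinct points $c$ and $c_{j+1}$, so all the $\alpha_j$ are equal.
Hence $F$ is supported on the orbit of $(c_1,\dots,c_4)$.
It is invariant and positive there, so it is a positive multiple of the indicator function of that orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
We show that $\cQ=\cP=\cS^A$.
Consider the orbit of a tuple $(c_1,\dots,c_n)$.
If the $c_j$ are all equal, its indicator function is in Temperley-Lieb.
Otherwise, by Lemma \ref{lem:crossing} we may permute the variables so that $c_1\ne c_2$.
The indicator function is then the pointwise product of those of the orbits of the triples $(c_1,c_2,c_j)$.
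Thus $\cQ=\cS^A$.

Now let $f\in\cP_n$.
Since $\cP$ contains $\cS^A$ and the crossing, we may cut $f$ down to a single $A$-orbit, and we must show that it is constant there.
On the orbit of constant tuples this follows from translation invariance.
On any other orbit we may assume that $x_1\neq x_2$, so that $x_1$ and $x_2$ determine the remaining variables.
Summing $f$ over those variables gives an element of $\cP_2$, which is $A$-invariant by Lemma \ref{lem:schur}.
So $f$ is constant on the orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
The fixed vectors of a quantum permutation group form a planar subalgebra $\cP$ of $\cS$, and this subalgebra determines the quantum group \cite{Banica}.
If the quantum group contains a $p$-cycle, then $\cP$ is translation invariant for a suitable labelling of $\Omega$.
If it is not doubly transitive, then $\dim\cP_2>2$.
So $\cP=\cS^A$ and the quantum group is $A$.

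The quantum automorphism group of a vertex-transitive digraph of prime order contains a $p$-cycle.
The adjacency matrix lies in $\cP_2$, and it lies outside Temperley-Lieb unless the digraph is complete or empty.
\end{proof}

\begin{rem}
Taking $k=(p-1)/2$ gives, for every odd prime $p$, a subfactor planar algebra of index $p$ which is generated by a single 2-box and has $\dim\cP_2=3$ and $\dim\cP_3=2p+3$.
For $p=5$ this is the planar algebra of \cite{BJ} with $\dim\cP_3=13$.
\end{rem}

\section{Weeds at index 6}\label{sec:six}

\subsection{Notation}

Let $N\subset M$ be a subfactor, and let $X$ be the $N-M$ bimodule $L^2(M)$.
The graph $\Gamma_+$ records the $N-N$ and $N-M$ bimodules, and $\Gamma_-$ records the $M-M$ and $M-N$ bimodules.
A \underline{weed} of depth $d$ is a pair of finite rooted bipartite graphs with dual data, all of whose vertices have depth at most $d$.
A subfactor \underline{realises} a weed if the weed is the truncation of $(\Gamma_+,\Gamma_-)$ to depth $d$.
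We do not allow translations.
At index 6 all valences are at most 6, so only finitely many weeds of each depth are relevant, and they can be listed.

Let $v$ be an odd vertex of $\Gamma_+$ of depth at most $d-2$.
The weed determines the multisets of irreducible summands of $v\otimes\overline X\otimes X$ and of $X\otimes\overline X\otimes v$.
The first is given by the paths of length 2 from $v$ in $\Gamma_+$.
The second is given by the paths of length 2 from $\overline v$ in $\Gamma_-$, after taking duals.
Let $\mathsf R(v)$ be the first multiset with three copies of $v$ removed, and let $\mathsf L(v)$ be the second with two copies of $v$ removed.
Any condition below on $\mathsf R(v)$ or $\mathsf L(v)$ includes the requirement that these copies are present.

Write $H=\langle a\rangle=\Integer/2\Integer$, $K=\langle b\rangle=\Integer/3\Integer$ and $\Delta=H*K$.
Suppose that $H$ and $K$ act outerly on a ${\rm II}_1$ factor $P$, and let $G$ be the subgroup of $\Out(P)$ they generate.
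We recall the description in \cite{BH} of the irreducible index 6 subfactor $P^H\subset P\rtimes K$.
Since $H$ and $K$ have coprime orders, the odd vertices of $\Gamma_+$ are the double cosets $HgK$, with $X=HK$.
The subfactor has finite depth exactly when $G$ is finite.
Tensoring on the right by $\overline X\otimes X$ sends $HgK$ to the sum of the $HgkhK$, and tensoring on the left by $X\otimes\overline X$ sends it to the sum of the $HkhgK$, where $h\in H$ and $k\in K$.
Therefore
\begin{equation}\label{eq:RL}
\mathsf R(HgK)=\{Hgb^jaK: j=0,1,2\},\qquad
\mathsf L(HgK)=\{Hb^ihgK: i=1,2,\ h\in H\}.
\end{equation}
Every quotient $G$ of $\Delta$ in which $a$ and $b$ are nontrivial occurs, with $P$ hyperfinite.

Call a weed of depth at least 3 \underline{group-like} if the roots have valence 1 and $\Gamma_-$ has exactly two univalent vertices at depth 2.
The next lemma is standard; compare \cite{LMP}.

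\begin{lem}\label{lem:BH}
An index 6 subfactor which realises a group-like weed has the form $P^H\subset P\rtimes K$.
Conversely, the truncations of depth at least 3 for $P^H\subset P\rtimes K$ are group-like if $aKa\ne K$ in $G$.
\end{lem}
\begin{proof}
The univalent vertices at depth 2 are the nontrivial invertible summands of $\overline X\otimes X$.
Together with the trivial bimodule they form a group, here of order 3.
This gives an intermediate subfactor $P$ with $M=P\rtimes K$.
Then $[P:N]=2$, so $N=P^H$ by Goldman's theorem \cite{Goldman}.

Conversely, $\overline X\otimes X$ is the sum of three invertible bimodules and the bimodule of $KaK$.
The latter is irreducible of dimension 3 when $aKa\neq K$.
\end{proof}

\subsection{Reading relations from a weed}

For a finite sequence of signs $\sigma=\epsilon_1\cdots\epsilon_m$, put
\[
g_\sigma=b^{\epsilon_1}a\,b^{\epsilon_2}a\cdots b^{\epsilon_m}a,\qquad [\sigma]=Hg_\sigma K .
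\]
Let $\sigma^{(j)}$ denote $\sigma$ with its last $j$ signs removed.
In any quotient of $\Delta$, equation \eqref{eq:RL} gives $\mathsf R([\emptyset])=\{[\emptyset],[+],[-]\}$.
For a nonempty sequence $\sigma=\epsilon\rho$ it gives
\begin{equation}\label{eq:signs}
\mathsf R([\sigma])=\{[\sigma^{(1)}],[\sigma+],[\sigma-]\},\qquad
\mathsf L([\sigma])=\{[+\sigma],[-\sigma],[(-\epsilon)\rho],[\rho]\}.
\end{equation}

Let $\Sigma$ be a finite set of sign sequences which is closed under taking subwords and contains $+$ and $-$.
Consider a weed of depth $d=2\max_{\sigma\in\Sigma}|\sigma|+3$.
A \underline{$\Sigma$-labelling} assigns to each $\sigma\in\Sigma$ an odd vertex $v_\sigma$ of $\Gamma_+$, of depth at most $2|\sigma|+1$, subject to the following conditions.
\begin{enumerate}[(L1)]
\item $\mathsf R(v_\emptyset)=\{v_\emptyset,v_+,v_-\}$.
\item Each $\mathsf R(v_\sigma)$ consists of three distinct vertices, and for $\sigma\neq\emptyset$ each $\mathsf L(v_\sigma)$ consists of four distinct vertices.
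\item If $\sigma=\epsilon\tau\epsilon'\in\Sigma$, then $\mathsf R(v_{\epsilon\tau})\cap\mathsf L(v_{\tau\epsilon'})\subset\{v_\sigma,v_{\sigma^{(2)}}\}$.
\end{enumerate}
Whether a given assignment is a $\Sigma$-labelling can be checked from the weed alone.
In $\Delta$ itself, distinct sequences give distinct double cosets, and \eqref{eq:signs} shows that $v_\sigma=[\sigma]$ is a $\Sigma$-labelling.

\begin{lem}\label{lem:read}
Suppose that $P^H\subset P\rtimes K$ realises a weed with a $\Sigma$-labelling.
After replacing $b$ by $b^{-1}$ if necessary, we have $v_\sigma=[\sigma]$ for all $\sigma\in\Sigma$.
Moreover, if $\sigma$ and $\sigma'$ are nonempty and
\begin{equation}\label{eq:equal}
v_\sigma=v_{\sigma'},\qquad v_{\sigma+}=v_{\sigma'+},\qquad v_{+\sigma}=v_{+\sigma'},
\end{equation}
then $g_\sigma=g_{\sigma'}$ in $G$.
\end{lem}
\begin{proof}
The vertex $v_\emptyset$ has depth 1, so it is $[\emptyset]$.
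By (L1) and (L2), we can choose the generator $b$ so that $v_\pm=[\pm]$.
Let $\sigma=\epsilon\tau\epsilon'$, and assume the claim for shorter sequences.
By \eqref{eq:signs}, $[\sigma]$ lies in $\mathsf R(v_{\epsilon\tau})\cap\mathsf L(v_{\tau\epsilon'})$.
It differs from $v_{\sigma^{(2)}}=[\sigma^{(2)}]$, because $\mathsf R(v_{\epsilon\tau})$ has three distinct elements.
So $[\sigma]=v_\sigma$ by (L3).

Now assume \eqref{eq:equal}.
The first equality gives $g_{\sigma'}=hg_\sigma b^j$ for some $h\in H$ and some $j$.
The second becomes $Hg_\sigma b^{j+1}aK=Hg_\sigma baK$, so $b^j=1$ by \eqref{eq:RL} and (L2).
The third then becomes $Hbahg_\sigma K=Hbag_\sigma K$, so $h=1$ for the same reason.
\end{proof}

\subsection{Realising labelled weeds}\label{sec:realise}

Let $S$ be a finite set.
For a sign sequence $u$, let $u^*$ be obtained by reversing it and negating all its signs, so that $g_u^{-1}=ag_{u^*}a$.
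Choose $\ell\ge10^5$ and sign sequences $u_s$ of length $\ell$, for $s\in S$, such that no word of length at least $\ell/1000$ occurs twice among the $u_s$ and $u_s^*$.
Random sequences have this property when $\ell$ is large, so such a choice can be found by search.
Let $\Sigma$ be the set of subwords of the sequences $+u_su_t+$, for $s,t\in S$.
It contains both signs.

Let $Q$ be a group generated by elements $x_s$, for $s\in S$, such that $x_s\ne1$ and $x_sx_t\ne1$ for all $s$ and $t$.
Put $F=Q*H*K$, and measure words by their length in this free product.
Define
\[
\widetilde G=F\big/\big\langle\!\big\langle\,x_s^{-1}g_{u_s}:s\in S\,\big\rangle\!\big\rangle .
\]
This group is generated by $a$ and $b$, and its relators have length $2\ell+1$.

By the choice of the $u_s$, a word of length at least $\ell/400$ occurs in at most one position in at most one of the words $g_{u_s}^{\pm1}$.
A piece contains at most one letter from $Q$, so the relators satisfy the small cancellation condition $C'(1/100)$ over $F$.
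We use Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS}.
In our case it says that a nontrivial reduced word of $F$ which is trivial in $\widetilde G$ contains more than $97\%$ of a cyclic permutation of a relator or of its inverse.
In particular, nontrivial words of length at most $\ell$ remain nontrivial in $\widetilde G$.

\begin{lem}\label{lem:conj}
Let $\sigma\in\Sigma$, and let $x,y\in\Delta$ have length at most 5.
If $xg_\sigma=g_\sigma y$ in $\widetilde G$, then $xg_\sigma=g_\sigma y$ in $\Delta$.
\end{lem}
\begin{proof}
If $x$ or $y$ is trivial, then both are, since short words survive in $\widetilde G$.
So assume that neither is trivial.

Apart from at most one sign at each end, $\sigma$ is the concatenation $\sigma_1\sigma_2$ of a subword of some $u_s$ and a subword of some $u_t$.
If both are nonempty, then $\sigma_1$ is a suffix and $\sigma_2$ is a prefix.
If $\sigma_1$ has length greater than $\ell/2$, write $u_s=\rho\sigma_1\rho'$ and replace $g_{\sigma_1}$ by $g_\rho^{-1}x_sg_{\rho'}^{-1}$.
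Do the same for $\sigma_2$.
We find that $g_\sigma$ is equal in $\widetilde G$ to a word
\[
c\,A\,q\,A'\,c',
\]
where $c,c'\in\{1,ba\}$, $q\in Q$, and $A,A'$ are subwords of length at most $\ell$ of words $g_{u_r}^{\pm1}$.
According to the number of replacements, one of the following holds.
\begin{enumerate}[(i)]
\item $q=1$, $A=g_{\sigma_1}$ and $A'=g_{\sigma_2}$.
\item $q$ is $x_s$ or $x_t$. Either $|A|+|A'|<\ell$, or one of $A,A'$ is taken from a word $g_{u_r}$ and the other from a word $g_{u_{r'}}^{-1}$.
\item $q=x_sx_t$, and $A,A'$ are taken from $g_{u_s}^{-1}$ and $g_{u_t}^{-1}$ respectively.
\end{enumerate}

In case (i), let $z=xg_\sigma y^{-1}g_\sigma^{-1}$.
If $z=1$ in $F$ we are done, so suppose not.
In the other cases, let
\[
z=q\cdot(A'c')y^{-1}(A'c')^{-1}\cdot q^{-1}\cdot(cA)^{-1}x(cA),
\]
which is nontrivial in $F$.
In all cases $z$ is trivial in $\widetilde G$.
So its reduced form has a subword $Z$ which is more than $97\%$ of a cyclic permutation of a relator or of its inverse.

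The reduced form of $z$ consists of one portion of each of $A^{\pm1}$ and $A'^{\pm1}$, together with at most 50 other letters.
Call a portion long if it contributes at least $\ell/100$ letters to $Z$.
A long portion determines the word $g_{u_r}^{\pm1}$ which contains it, and its position in that word.
So all long portions come from the same word $g_{u_r}^{\pm1}$.
In particular, $A$ and $A^{-1}$ cannot both be long, and neither can $A'$ and $A'^{-1}$.
The long portions contribute more than $1.8\ell$ letters in total.
Hence there are exactly two of them, one from $A^{\pm1}$ and one from $A'^{\pm1}$, and each contributes more than $0.8\ell$ letters.

In case (i), these portions come from $A$ and $A'$, or from their inverses, and they are adjacent in $Z$.
Taking inverses if necessary, we see the end of $g_{u_s}$ followed in $Z$ by a letter of $\Delta$.
But in the relator it is followed by a letter of $Q$, which is a contradiction.

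In cases (ii) and (iii), the reduced form of $z$ is
\[
q\cdot w'y_0w'^{-1}\cdot q^{-1}\cdot w^{-1}x_0w ,
\]
where $w'$ is an initial segment of $A'c'$, $w$ is a final segment of $cA$, and $x_0,y_0$ are short.
Since $Z$ is a contiguous subword, its long portions lie in $w'^{-1}$ and $w^{-1}$, and it contains the letter $q^{-1}$ between them.
Thus $A$ and $A'$ come from the same word $g_{u_r}^{\pm1}$, and $|A|+|A'|>\ell$.
This excludes case (ii).
In case (iii) it gives $r=s=t$.
The letter of $Q$ in the relator is then $x_s^{-1}$, so $x_s^{-2}=x_s^{-1}$, contradicting $x_s\ne1$.
\end{proof}

\begin{prop}\label{prop:realise}
The weed of depth $d$ of the subfactor associated with $\widetilde G$ is group-like, and $v_\sigma=[\sigma]$ is a $\Sigma$-labelling of it.
If $x_s\ne x_t$, then $[u_s]\ne[u_t]$.
If $Q$ is finite, then all of this also holds for some finite quotient $G$ of $\widetilde G$.
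\end{prop}
\begin{proof}
Condition (L1) always holds.
By \eqref{eq:RL}, conditions (L2) and (L3) concern coincidences between double cosets of the form $Hw_1g_\tau w_2K$, with a common $\tau\in\Sigma$ and with $w_1,w_2$ of length at most 2.
Such a coincidence is a relation $xg_\tau=g_\tau y$ with $x$ and $y$ of length at most 5.
By Lemma \ref{lem:conj}, the same coincidence occurs in $\Delta$.
Since (L2) and (L3) hold in $\Delta$, they hold in $\widetilde G$.

As $[+]\ne[\emptyset]$, we have $aKa\ne K$, so the weed is group-like by Lemma \ref{lem:BH}.
If $[u_s]=[u_t]$, then $x_s=hx_tk$ in $\widetilde G$ for some $h\in H$ and $k\in K$.
This relation is short, so it holds in $F$, and hence $x_s=x_t$.

Suppose that $Q$ is finite.
Then Greendlinger's lemma gives a Dehn presentation, so $\widetilde G$ is hyperbolic.
A finitely presented $C'(1/6)$ quotient of a free product of finitely many finite groups acts properly and cocompactly on a CAT(0) cube complex \cite{MSt}.
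A hyperbolic group with such an action is virtually special, and hence residually finite \cite{Agol}.
The assertions above only require finitely many elements of $\widetilde G$ to be nontrivial, so they persist in a suitable finite quotient.
\end{proof}

\subsection{Undecidability}

We use two classical theorems about a finitely presented group $Q_0$ and a word $s_0$ in its generators.
There is no algorithm which decides whether $s_0\ne1$ in $Q_0$ (Novikov and Boone, see \cite[Section IV.7]{LS}).
There is also no algorithm which decides whether $s_0$ has nontrivial image in some finite quotient of $Q_0$ (Slobodskoi \cite{Slob}, see also \cite{BW}).

\begin{proof}[Proof of Theorem \ref{thm:six}]
Suppose we are given $Q_0$ and $s_0$.
After adding generators, we may assume that $s_0$ belongs to the generating set $S_0$, and that every relation has the form $st=r$ with $s,t,r\in S_0$.
Put $S=S_0\cup\{e\}$, and consider the system of equations
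\begin{equation}\label{eq:system}
x_sx_t=x_rx_e\quad\text{for each relation } st=r,\qquad\qquad x_sx_e=x_ex_s\quad\text{for each }s\in S_0 .
\end{equation}
A solution in a group $G$ gives a homomorphism $Q_0\to G$ by $s\mapsto x_sx_e^{-1}$.

Choose the $u_s$ and $\Sigma$ as in Section \ref{sec:realise}.
List all group-like weeds of depth $d$, with valences at most 6, which have a $\Sigma$-labelling such that
\begin{itemize}
\item $v_{u_{s_0}}\ne v_{u_e}$, and
\item \eqref{eq:equal} holds with $\sigma=u_su_t$ and $\sigma'=u_{s'}u_{t'}$, for each equation $x_sx_t=x_{s'}x_{t'}$ in \eqref{eq:system}.
\end{itemize}
This list is finite, and it is computable from $Q_0$ and $s_0$.
We claim that some weed on the list is realised at index 6 if and only if $s_0\ne1$ in $Q_0$.
We also claim that some weed on the list is realised by a finite depth subfactor of index 6 if and only if $s_0$ survives in a finite quotient of $Q_0$.
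The theorem follows from these two claims.

Suppose that a weed on the list is realised at index 6.
By Lemma \ref{lem:BH} the subfactor is $P^H\subset P\rtimes K$, with group $G$.
By Lemma \ref{lem:read}, the elements $x_s=g_{u_s}$ solve \eqref{eq:system} in $G$, and $x_{s_0}\ne x_e$.
So $s_0$ has nontrivial image in $G$.
If the subfactor has finite depth, then $G$ is finite.

Conversely, suppose that $s_0$ is nontrivial in a quotient $Q_1$ of $Q_0$.
Let $\zeta$ generate $\Integer/3\Integer$, and let $Q$ be the subgroup of $Q_1\times\Integer/3\Integer$ generated by $x_e=(1,\zeta)$ and the elements $x_s=(s,\zeta)$ for $s\in S_0$.
These elements solve \eqref{eq:system}.
They and their pairwise products are nontrivial, and $x_{s_0}\ne x_e$.
Since $g_{u_s}=x_s$ in $\widetilde G$, Proposition \ref{prop:realise} gives an index 6 subfactor whose weed is on the list.
If $Q_1$ is finite, the same proposition gives one of finite depth.
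\end{proof}

\begin{cor}
Fix a sound, recursively axiomatised theory in which these statements can be expressed.
Then there is a weed which is not realised by any finite depth subfactor of index 6, but for which the theory cannot prove this.
\end{cor}
\begin{proof}
Otherwise, searching for proofs would enumerate the pairs $(Q_0,s_0)$ such that $s_0$ dies in every finite quotient.
The remaining pairs can be enumerated by listing homomorphisms to finite groups.
This contradicts Slobodskoi's theorem.
\end{proof}

Thus no effective collection of obstructions can eliminate all the weeds which have no finite depth extension at index 6.
Setting aside the composite subfactors, as proposed in \cite{IMPPS}, removes every weed used in our proof, and some restriction of this kind is necessary for a classification by principal graphs to continue.

\end{document}
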